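# Stable rank one from comparison and K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let A be a C\*-algebra whose Cuntz semigroup has m-comparison for some m. For example, A may have strict comparison, be Z-stable, or have finite nuclear dimension. We prove that A has stable rank one if and only if it has no purely infinite simple subquotient and K₁(A) → K₁(A/I) is surjective for every ideal I. No simplicity, separability, exactness or divisibility is assumed. We also compute the stable rank of every pure C\*-algebra, and of A⊗Z and A⊗W for arbitrary A.

## 1. Introduction

Ideals are closed and two-sided unless stated otherwise. A *subquotient* is a quotient of an ideal. We write Z for the Jiang–Su algebra and W for the Razak–Jacelon algebra.

### Previous results

Elliott, Gong, Lin and Niu proved that a separable simple stably projectionless C\*-algebra of generalized tracial rank at most one has strict comparison and stable rank one, and they computed its Cuntz semigroup [EGLN, 9.4, 11.5, 11.11]. Stable rank one for finite simple Z-stable algebras is due to Rørdam [Rø] in the unital case and to Fu, Li and Lin [FLL] in general.

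The strongest results of this kind that I know for simple algebras are the following.

- Lin [Lin] proved stable rank one for separable finite simple *pure* algebras. Pure means that the Cuntz semigroup is almost unperforated and almost divisible.
- Thiel [Th2] proved that strict comparison *by traces* implies pureness for simple non-elementary algebras. With Lin's theorem, this gives stable rank one for finite simple algebras with strict comparison whose quasitraces are traces.

Much less was known without simplicity.

- An extension of two algebras of stable rank one has stable rank one exactly when its index map vanishes [Ni, LR].
- Robert [Ro2] showed that if A is Z-stable and its quotients are projectionless, then the elements of A are limits of invertibles of the unitization. This is weaker than stable rank one.
- Santiago [Sa, Theorem 1.4] characterized stable rank one by the vanishing of index maps for limits of recursive subhomogeneous algebras with no dimension growth and *finitely many ideals*. He also proved sr(A⊗W) = 1 for a class of algebras A containing the limits of separable type I algebras. He raised the problem of computing sr(A⊗Z) for non-simple A, and gave evidence that sr(A⊗Z) ≤ sr(A).

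### New results

For x, y in the Cuntz semigroup Cu(A), write x <ₛ y if (k+1)x ≤ ky for some k ≥ 1. The algebra A has **m-comparison** if
$$x<_s y_0,\ \dots,\ x<_s y_m\quad\Longrightarrow\quad x\le y_0+\dots+y_m .$$
The case m = 0 is almost unperforation, that is, strict comparison by quasitraces. It holds for pure algebras and for Z-stable algebras [Rø, Theorem 4.5]. Nuclear dimension at most m implies m-comparison [Ro1].

We say that A has **K₁-lifting** if K₁(A) → K₁(A/I) is surjective for every ideal I. Equivalently, K₀(I) → K₀(A) is injective for every I. This is automatic if A is simple.

**Theorem A.** *Let A be a C\*-algebra with m-comparison for some m ≥ 0. Then A has stable rank one if and only if A has K₁-lifting and has no purely infinite simple subquotient.*

In particular, this characterizes stable rank one among all C\*-algebras of finite nuclear dimension. None of the three conditions can be dropped. Villadsen's simple stably finite algebras of higher stable rank [Vi] show this for comparison, C(𝕋²) shows it for K₁-lifting, and O₂ shows it for the last condition.

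The theorem is new already for simple algebras.

**Corollary B.** *A simple C\*-algebra with m-comparison for some m is purely infinite or has stable rank one. A separable simple non-elementary C\*-algebra with almost unperforated Cuntz semigroup is pure.*

The first statement contains the stable rank theorems of [EGLN, Rø, FLL, Lin]. It removes Lin's divisibility hypothesis and weakens his comparison hypothesis. The second removes, for separable simple algebras, the assumption in [Th2] that quasitraces are traces.

**Theorem C.** *Suppose that Cu(A) is almost unperforated and that A has no nonzero finite-dimensional quotient; for example, suppose that A is pure. If A has a unital purely infinite simple quotient, then sr(A) = ∞. Otherwise sr(A) ≤ 2.*

Theorems A and C together determine the stable rank of every pure C\*-algebra. The next result solves Santiago's problem. Call D *stably finite* if, for every k, every isometry in the unitization of Mₖ(D) is unitary.

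**Corollary D.** *Let A be any C\*-algebra.*

1. *If A has K₁-lifting and all its simple subquotients are stably finite, then sr(A⊗Z) = 1. If A has a unital simple quotient that is not stably finite, then sr(A⊗Z) = ∞. In all other cases sr(A⊗Z) = 2.*
2. *sr(A⊗Z) ≤ sr(A).*
3. *If all simple subquotients of A are stably finite, then sr(A⊗W) = 1. Otherwise sr(A⊗W) = 2.*

### Method

The main tool is Proposition 3.2. It approximates a partially left invertible element by invertibles, making one correction of small rank at a time. Each correction is a product of three elementary operators, as in the classical treatment of unimodular vectors in algebraic K-theory [Ba]. The number of corrections is irrelevant, and this is why no divisibility is needed. Sums of many conjugates of a small element obtained from Glimm's lemma are also used in [Th2], there to approximate ranks.

## 2. Standard facts

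Let A⁺ be A with a new unit adjoined. The stable rank sr(A) is the least n such that the left invertible columns are dense in M_{n,1}(A⁺). It equals one exactly when GL(A⁺) is dense in A⁺. Stable rank one passes to ideals, quotients, matrix algebras and inductive limits. It is invariant under stable isomorphism and implies stable finiteness. See [Ri].

Write Her(a) for the closure of aAa, ≾ for Cuntz subequivalence, and [a] for the Cuntz class of a. A simple algebra D ≠ ℂ is purely infinite exactly when b′ ≾ b for all nonzero b, b′ ∈ D₊. In that case it contains a nonzero properly infinite projection.

We use the following facts. For (F1)–(F3) see [KR, APT].

**(F1)** We have [x\*x] = [xx\*] and x\*ax ≾ a. If 0 ≤ a ∈ Her(b), then a ≾ b. Also [a+b] ≤ [a]+[b], with equality if ab = 0. If A is a hereditary subalgebra of B, then Cu(A) → Cu(B) is an order embedding.

**(F2)** We have [c] = sup_{η>0} [(c−η)₊]. If c ≥ 0 lies in the ideal generated by s ≥ 0 and η > 0, then [(c−η)₊] ≤ M[s] for some integer M ≥ 1.

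**(F3)** The map Cu(A) → Cu(A/I) is onto. The images of x and y satisfy $\bar x\le\bar y$ exactly when x ≤ y+z for some z ∈ Cu(I).

It follows that m-comparison passes to ideals and quotients. For quotients, note that (k+1)x ≤ kyⱼ+zⱼ implies x <ₛ yⱼ+zⱼ.

**(F4)** The inclusion of a full hereditary subalgebra induces an isomorphism in K-theory. If Her(a) has stable rank one, then so does the ideal I generated by a. Indeed, I is the directed union of the σ-unital algebras Her(a+b), b ∈ I₊, and each is stably isomorphic to Her(a) by [Br].

Call c ∈ R₊ **N-fold in R** if R₊ contains N pairwise orthogonal elements that are Cuntz equivalent to c. Let R_N be the ideal of R generated by its N-fold elements.

**(F5)** Every irreducible representation of R/R_N has dimension less than N.

To see this, let π be an irreducible representation of R of dimension at least N. Glimm's lemma [RR, Proposition 3.10] gives a nonzero homomorphism C₀((0,1])⊗M_N → π(R). It lifts to R because the cone is projective [Lo]. Hence π(R_N) ≠ 0.

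Finally, we use Schur complements:

**(F6)** If $\begin{pmatrix}\alpha&\beta\\ \gamma&\omega\end{pmatrix}$ and its square block ω are invertible, then α − βω⁻¹γ is invertible. Consequently, if z⊕1ₙ is a limit of invertibles, then so is z.

## 3. Corrections of small rank

In this section B is an arbitrary unital C\*-algebra and h ∈ B₊.

**Definition 3.1.** An element a ∈ B₊ is **h-small** if, for every b ∈ B₊ with [b] ≤ 3[a] and every δ > 0, there is y ∈ B with
$$hy=0,\qquad a\precsim y^*y,\qquad y^*by\le\delta\,y^*y .$$

**Proposition 3.2.** *Let J be an ideal of B generated by a set of h-small elements. Suppose that T ∈ 1+J and S ∈ B satisfy STh = h. Then Th lies in the closure of GL(B).*

*Proof.* Let H be the closure of hB, so that STζ = ζ for ζ ∈ H. Regard B as the constant sequences in B_∞ = ℓ^∞(B)/c₀(B). Call a set F ⊂ H *attainable* if there is w ∈ GL(B_∞) with wζ = Tζ for all ζ ∈ F.

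**Step 1.** *If F is attainable, ξ ∈ H, and ξ\*ξ ≾ a for some h-small a, then F∪{ξ} is attainable.*

Choose w for F. In B_∞ put
$$T'=w^{-1}T,\qquad S'=Sw,\qquad \Delta=T'-1 .$$
Then Δζ = 0 for ζ ∈ F, and S′T′ζ = ζ for ζ ∈ H. Choose bounded sequences (Δₙ) and (Sₙ) representing Δ and S′. Set
$$d_n=\Delta_n\xi,\qquad \varphi_n=\min(1,\,n\,d_nd_n^*).$$
Then ‖(1−φₙ)dₙ‖² ≤ 1/n and φₙ ≾ dₙ\*dₙ ≾ ξ\*ξ ≾ a. Therefore
$$b_n=\varphi_n+\Delta_n^*\varphi_n\Delta_n+(\Delta_nS_n)^*\varphi_n(\Delta_nS_n)$$
satisfies [bₙ] ≤ 3[a].

Take yₙ from Definition 3.1 for bₙ and δ = 1/n. Since φₙ ≾ yₙ\*yₙ, there is tₙ ∈ B such that Vₙ = yₙtₙ satisfies ‖Vₙ\*Vₙ − φₙ‖ < 1/n. Then
$$\|V_n\|^2\le2,\qquad V_n^*h=0,\qquad V_n^*b_nV_n\le \tfrac1nV_n^*V_n .$$
Let V, φ, b ∈ B_∞ be the classes of (Vₙ), (φₙ), (bₙ). We have V\*V = φ and V\*bV = 0. For X ∈ {1, Δ, ΔS′},
$$(VXV)^*(VXV)=V^*X^*\varphi XV\le V^*bV=0,$$
so VXV = 0. Thus V\*, VΔ and VΔS′ all have square zero, and
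$$w'=(1-V\Delta S')(1+V^*)(1+V\Delta)$$
is invertible in B_∞.

Let ζ ∈ F∪{ξ}. Then V\*ζ = 0, since ζ ∈ H. Also V\*VΔζ = Δζ: for ζ ∈ F both sides vanish, and for ζ = ξ this follows from the choice of φₙ. Hence
$$\begin{aligned}
(1+V\Delta)\zeta&=\zeta+V\Delta\zeta,\\
(1+V^*)(\zeta+V\Delta\zeta)&=\zeta+\Delta\zeta+V\Delta\zeta=T'\zeta+V\Delta\zeta,\\
(1-V\Delta S')(T'\zeta+V\Delta\zeta)&=T'\zeta .
\end{aligned}$$
The last line uses S′T′ζ = ζ and VΔS′V = 0. So ww′ζ = Tζ, which proves Step 1.

**Step 2.** Fix δ > 0. The algebraic ideal generated by the given h-small elements is dense in J, so it contains an approximate unit for J. Since (T−1)h^{1/2} ∈ J, we can choose a positive contraction
$$e=\sum_{i=1}^l u_ia_iv_i\qquad(u_i,v_i\in B,\ a_i\ h\text{-small})$$
such that q = h^{1/2}(1−e)h^{1/2} satisfies ‖(T−1)q‖ < δ.

Put ξ₀ = (q−δ)₊ ∈ H and g = q·max(q,δ)⁻¹. Then gξ₀ = ξ₀ and ‖(T−1)g‖ < 1. So 1+(T−1)g is invertible and sends ξ₀ to Tξ₀. Thus {ξ₀} is attainable.

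For 1 ≤ i ≤ l put ξᵢ = h^{1/2}uᵢaᵢvᵢh^{1/2} ∈ H. Then ξᵢ\*ξᵢ ≾ aᵢ. Applying Step 1 l times shows that {ξ₀,…,ξ_l} is attainable. The sum
$$p=\sum_{i=0}^l\xi_i=(q-\delta)_++h^{1/2}eh^{1/2}$$
is positive and satisfies ‖p−h‖ ≤ δ. Moreover Tp = wp for some w ∈ GL(B_∞).

A bounded sequence (wₙ) representing w is eventually invertible. Hence Tp = lim wₙ(p+1/n) is a limit of invertibles of B. Now let δ → 0. ∎

## 4. Small elements from comparison

**Lemma 4.1.** *Let A have m-comparison. Let c ∈ A₊ be nonzero, let η > 0, and put a = (c−η)₊. If (k+1)[c] ≤ k[a] for some k ≥ 1, then the ideal generated by c has a purely infinite simple quotient.*

*Proof.* The elements a and c generate the same ideal L. An ideal L′ of L is therefore proper if and only if dist(c, L′) ≥ η. This condition passes to closures of increasing unions. By Zorn's lemma, L has a simple quotient D.

The image ā of a in D is nonzero, and (k+1)[ā] ≤ k[ā]. Hence l[ā] ≤ k[ā] for all l. By (F2), every element of Cu(D) is at most k[ā]. Also, D is not elementary, since otherwise ā would have finite nonzero rank.

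Let b, b′ ∈ D₊ be nonzero. Since Her(b) is infinite-dimensional, it contains pairwise orthogonal nonzero positive elements b₀,…,bₘ. By (F2) there is M with [ā] ≤ M[bⱼ] for all j. Then
$$(kM+1)[b']\le k[\bar a]\le kM[b_j].$$
By m-comparison in D, we get [b′] ≤ Σ[bⱼ] ≤ [b]. So D is purely infinite. ∎

**Lemma 4.2.** *Let x, s ∈ Cu(A) satisfy 5x ≤ s+3x and x ≤ Ms for some M ≥ 1. Then x <ₛ s.*

*Proof.* By induction, (2k+3)x ≤ ks+3x ≤ (k+3M)s for all k ≥ 1. Taking k = 3M gives (6M+1)x ≤ 6Ms. ∎

**Lemma 4.3.** *Let A have m-comparison and no purely infinite simple subquotient. Suppose that A is a hereditary subalgebra of a unital C\*-algebra B. Let h ∈ B₊, and let R ⊂ A be a C\*-subalgebra with hR = 0. If c is 5(m+1)-fold in R and η > 0, then a = (c−η)₊ is h-small in B.*

*Proof.* Adding the copies of c in groups of five gives pairwise orthogonal r₀,…,rₘ ∈ R₊ with [rⱼ] = 5[c]. Let b ∈ B₊ satisfy [b] ≤ 3[a], and let δ > 0. Put
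$$s_j=(r_j^2-\delta^{-1}r_jbr_j)_+\in\overline{r_jBr_j}\subset A .$$
Since rⱼ² ≤ sⱼ + δ⁻¹rⱼbrⱼ, (F1) gives
$$5[c]\le[s_j]+3[a]\quad\text{in }\mathrm{Cu}(A).\tag{1}$$

Let K be the ideal of A generated by sⱼ. In A/K, (1) becomes $5[\bar c]\le3[\bar a]$. By Lemma 4.1 and the hypothesis on subquotients, c ∈ K. Now (F2), (1) and Lemma 4.2 give [a] <ₛ [sⱼ]. This holds for every j, so [a] ≤ Σ[sⱼ].

Put yⱼ = rⱼsⱼ^{1/2} and y = Σyⱼ. Then hy = 0 and
$$y_j^*y_j-\delta^{-1}y_j^*by_j=s_j^2\ge0 .$$
Since yᵢ\*yⱼ = 0 for i ≠ j, we have y\*y = Σyⱼ\*yⱼ ≥ Σsⱼ². The sⱼ are pairwise orthogonal, so a ≾ y\*y. Finally,
$$y^*by\le(m+1)\sum_jy_j^*by_j\le(m+1)\delta\,y^*y .$$
As δ was arbitrary, a is h-small. ∎

## 5. Consequences of K₁-lifting

The K₁ form of the definition shows that K₁-lifting passes to quotients. It also passes to every hereditary subalgebra C ⊂ A. Indeed, let I₀ be an ideal of C, and let I be the ideal of A that it generates. The composite K₀(I₀) ≅ K₀(I) → K₀(A) is injective and factors through K₀(C).

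**Lemma 5.1.** *Let A have K₁-lifting, let J be an ideal of A, and let x ∈ A⁺ be invertible modulo J.*

1. *There are n ≥ 1 and Y ∈ GL_{n+1}(A⁺) with Y − (x⊕1ₙ) ∈ M_{n+1}(J).*
2. *If J has stable rank one, then x is a limit of invertibles of A⁺.*

This is the usual extension argument [Ni, LR].

*Proof.* (1) The K₁-class of x+J lifts. So for large n, the image of x⊕1ₙ is the product of a liftable invertible and an element of the identity component of GL_{n+1}(A⁺/J). Elements of that component also lift to invertibles.

(2) The lower right block of Y lies in 1ₙ+Mₙ(J). Perturb it within this set so that it becomes invertible and Y stays invertible. By (F6), the Schur complement u is invertible, and u−x ∈ J. Then u⁻¹x ∈ 1+J is a limit of invertibles. ∎

The next lemma treats the part of the algebra in which there are no small elements. Recall that A is type I if every nonzero quotient contains a nonzero positive element a with Her(a) commutative.

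**Lemma 5.2.** *A type I C\*-algebra A with K₁-lifting has stable rank one.*

*Proof.* First let A be commutative, so that A⁺ = C(X), and A consists of the functions vanishing at a point ∞. Let f ∈ C(X) and 0 < ε < |f(∞)|. Then f is invertible modulo the ideal J ⊂ A of functions vanishing on X₀ = {|f| ≥ ε}. Take Y from Lemma 5.1(1). The function g = det Y vanishes nowhere and equals f on X₀. So max(|f|,ε)·g/|g| is invertible and within 2ε of f. Hence sr(A) = 1.

In general, Zorn's lemma gives an ideal L that is maximal among the ideals of stable rank one, where the zero ideal is allowed. Suppose L ≠ A. Choose a nonzero a ∈ (A/L)₊ with Her(a) commutative, and let L′/L be the ideal it generates.

Since Her(a) has K₁-lifting, it has stable rank one. By (F4), so does L′/L. Thus every element of (L′)⁺ is a limit of elements that are invertible modulo L. Lemma 5.1(2), applied to L ⊂ L′, gives sr(L′) = 1. This contradicts maximality. ∎

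**Lemma 5.3.** *Let A have m-comparison, K₁-lifting, and no purely infinite simple subquotient. For every ideal I of A, the left invertible elements of A⁺/I are invertible.*

*Proof.* The hypotheses pass to A/I, so assume I = 0. By polar decomposition, it suffices to show that every isometry v ∈ A⁺ is unitary.

Suppose that q = 1−vv\* ∈ A is nonzero, and let L be the ideal it generates. The class of q vanishes in K₀(A⁺), hence in K₀(A). By K₁-lifting it vanishes in K₀(L), and by (F4) it vanishes in K₀(qLq). Therefore the direct sums of k+1 and of k copies of q are Murray–von Neumann equivalent for some k ≥ 1. Lemma 4.1, with c = 2q and η = 1, now produces a purely infinite simple subquotient. This is a contradiction. ∎

## 6. Proofs of Theorem A and Corollary B

We use the following notation here and in Section 7. For an element or a column x over A⁺, and for ε > 0, put
$$r=(\varepsilon^2-x^*x)_+,\qquad h=1-\varepsilon\max(|x|,\varepsilon)^{-1}.\tag{2}$$
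Functional calculus gives
$$0\le h\le1,\qquad rh=0,\qquad x^*x+r\ge\varepsilon^2,\qquad\|x-xh\|\le\varepsilon .\tag{3}$$

*Proof of Theorem A.* Suppose that sr(A) = 1. Then all subquotients have stable rank one, so none is simple and purely infinite. The image of GLₖ(A⁺) in GLₖ(A⁺/I) is a dense subgroup containing the identity component, so it is the whole group. This gives K₁-lifting. This direction does not use comparison.

Conversely, assume that A has K₁-lifting and no purely infinite simple subquotient. It suffices to approximate each x ∈ 1+A by invertibles. Fix 0 < ε < 1 and define r and h by (2). Then r ∈ A.

Put R = Her(r) and N = 5(m+1). Let I and J ⊂ I be the ideals of A generated by R and by R_N, respectively. We work first modulo I, then modulo J, and then in A⁺.

*Modulo I.* By (3), x is left invertible modulo I. By Lemma 5.3, it is invertible modulo I.

*Modulo J.* The image of R in I/J is a full hereditary subalgebra, and it is subhomogeneous by (F5). So every nonzero quotient of I/J has a nonzero subhomogeneous hereditary subalgebra. Hence I/J is type I. By Lemma 5.2, it has stable rank one.

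Lemma 5.1(2), applied to I/J ⊂ A/J, shows that x+J is a limit of invertibles. So we can choose x′ ∈ A⁺ that is invertible modulo J and so close to x that ‖x′−x‖ < ε and x′\*x′+r is invertible. Put
$$\sigma=(x'^*x'+r)^{-1}x'^* .$$
Since rh = 0, we have σx′h = h.

*In A⁺.* Take n and Y from Lemma 5.1(1) for x′ and J. Let B = M_{n+1}(A⁺), and regard A as a hereditary subalgebra in the upper left corner. Put
$$\tilde h=h\oplus1_n,\qquad T=Y^{-1}(x'\oplus1_n),\qquad S=(\sigma\oplus1_n)Y .$$
Then T ∈ 1+M_{n+1}(J), $ST\tilde h=\tilde h$ and $\tilde hR=0$.

By Lemma 4.3, the elements (c−η)₊, where c is N-fold in R and η > 0, are $\tilde h$-small. They generate the ideal M_{n+1}(J) of B. By Proposition 3.2,
$$x'h\oplus1_n=YT\tilde h$$
is a limit of invertibles. By (F6), so is x′h. Since ‖x−x′h‖ ≤ 2ε and ε was arbitrary, x is a limit of invertibles. ∎

*Proof of Corollary B.* A simple algebra has K₁-lifting, so the first statement follows from Theorem A.

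Purely infinite simple algebras are pure. In the remaining case of the second statement, A is separable, simple and non-elementary, with strict comparison and stable rank one. Such an algebra is pure by the rank realization theorems [Th1, Theorem 8.11] and [APRT, Theorem 7.14]. This consequence is recorded in [Lin, Corollary 1.2 and Section 2]. ∎

## 7. Proof of Theorem C

A pure algebra has no nonzero finite-dimensional quotient, because almost divisibility passes to quotients and fails for matrix algebras. So pure algebras satisfy the hypotheses.

A unital purely infinite simple algebra has infinite stable rank, and stable rank does not increase in quotients [Ri, 6.5 and 4.3]. This proves the first assertion.

Now suppose that A has no unital purely infinite simple quotient. We must approximate a column x ∈ M_{2,1}(A⁺) by left invertible columns. After a small perturbation and multiplication by a matrix in GL₂(ℂ), we may assume that x ≡ (1,0)ᵗ modulo A.

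Fix ε > 0 and define r and h by (2). In B = M₂(A⁺), let $\tilde h=h\oplus0$. Let T have columns x and (0,1)ᵗ. Let S have first row (x\*x+r)⁻¹x\* and second row zero. Then T ∈ 1+M₂(A) and $ST\tilde h=\tilde h$.

**Claim.** *If c is 5-fold in A, η > 0 and a = (c−η)₊, then 0⊕a is $\tilde h$-small.*

Let b ∈ B₊ satisfy [b] ≤ 3[a], and let δ > 0. Then b ∈ M₂(A). Its lower right entry β ∈ A₊ satisfies [β] ≤ 3[a]. Put u = (δ−β)₊ ∈ A⁺, and let K be the ideal of A generated by the elements ueu with e ∈ A₊.

Suppose that K ≠ A. Since uA ⊂ K, the element 1−u/δ = min(1, β/δ) of A maps to a unit of A/K. Let D be a simple quotient of A/K. In Cu(D) we have
$$5[\bar c]\le[1_D]\le[\bar\beta]\le3[\bar a].$$
In particular $\bar c\neq0$. By Lemma 4.1, the unital simple quotient D is purely infinite, contrary to assumption. So K = A.

Hence there is a sequence of positive contractions eᵢ ∈ A such that c lies in the ideal generated by the elements ueᵢu. Let c₁,…,c₅ be the orthogonal copies of c, and put
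$$e=c_1+\dots+c_5+\sum_i2^{-i}e_i,\qquad s=ueu .$$
Then c lies in the ideal generated by s. Since u²+β is invertible in A⁺,
$$5[a]\le[e]=[e^{1/2}(u^2+\beta)e^{1/2}]\le[s]+3[a].$$
By (F2), Lemma 4.2 and almost unperforation, a ≾ s.

Put y = 0⊕ue^{1/2}. Then $\tilde hy=0$ and [y\*y] = [s] ≥ [a]. Since uβu ≤ δu², we also have y\*by ≤ δy\*y. This proves the claim.

By (F5) and the absence of finite-dimensional quotients, A₅ = A. So the elements in the claim generate the ideal M₂(A). By Proposition 3.2, $T\tilde h$ is a limit of invertible matrices. Its first column xh is therefore a limit of left invertible columns. Since ‖x−xh‖ ≤ ε, we conclude that sr(A) ≤ 2. ∎

## 8. Proof of Corollary D

Let E be Z or W. We use these facts from [JS, Ja]:

- E is simple, nuclear and Z-stable.
- E is the closure of an increasing union of subalgebras Eᵢ, each of which embeds in some C([0,1], Mₖ).
- Z is unital and ℂ → Z is a KK-equivalence.
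- W is non-unital, lies in the bootstrap class, and has zero K-theory.

Since E is simple and nuclear, the ideals of A⊗E are exactly the I⊗E with I an ideal of A [BO, Corollary 9.4.6]. The subquotients of A⊗E are the algebras (I/J)⊗E. By the Künneth theorem, A⊗Z has K₁-lifting exactly when A does, and A⊗W always has K₁-lifting. For nonzero D, the algebra D⊗E is unital exactly when both factors are.

Theorems A and C apply to A⊗E. So (1) and (3) follow from the next statement, which is standard.

*For simple D, the algebra D⊗E is purely infinite if and only if D is not stably finite.*

Suppose that D⊗E is purely infinite. Then (D⊗E)⁺ contains an element that is left invertible but not invertible. Such elements form an open set, so some (D⊗Eᵢ)⁺ contains one. Evaluating at a suitable point of [0,1] gives one in Mₖ(D)⁺. So D is not stably finite.

Conversely, suppose that Mₖ(D)⁺ contains a non-unitary isometry. Then so does (Mₖ(D)⊗Z)⁺. By Corollary B, Mₖ(D)⊗Z is purely infinite, and hence so is D⊗Z.

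To treat W, choose a nonzero properly infinite projection q ∈ D⊗Z and c₀ ∈ W₊ of norm one. In the simple algebra D⊗Z⊗W ≅ D⊗W, put
$$c=q\otimes c_0,\qquad a=(c-\tfrac12)_+=q\otimes(c_0-\tfrac12)_+ .$$
Then a ≠ 0 and 2[a] ≤ [a]. By (F2), every Cuntz class is at most [a], and in particular 2[c] ≤ [a]. By Lemma 4.1, D⊗W is purely infinite. This proves (1) and (3).

For (2), suppose first that sr(A) = 1. Then A has K₁-lifting and its subquotients are stably finite, so sr(A⊗Z) = 1 by (1).

Suppose next that 2 ≤ sr(A) < ∞. If a unital simple quotient D were not stably finite, then some Mₖ(D) would contain two isometries with orthogonal ranges. This would force sr(A) = ∞ by [Ri, 6.5, 6.1 and 4.3]. So sr(A⊗Z) ≤ 2 by (1). If sr(A) = ∞, there is nothing to prove. ∎
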